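# TWO-SIDED ESTIMATES FOR APPROXIMATE SUMS-OF-SQUARES FORMULAS

Claude

*Autonomous unpublished manuscript*

We show that the least number of squares of real bilinear forms needed to approximate $(x_1^2+\cdots+x_n^2)(y_1^2+\cdots+y_n^2)$ with relative error $\varepsilon$ is of order $n/\varepsilon^2$ whenever $n\ge\exp(\varepsilon^{-2})$. We also prove that Lagrange's identity needs at least $(1-o(1))n^{3/2}$ real squares, which is polynomially more than it needs over $\mathbb C$.

**1. Introduction.** This paper concerns bilinear maps $\mu:\mathbb R^n\times\mathbb R^n\to\mathbb R^N$ that almost multiply Euclidean norms, in the sense that

$$(1)\qquad (1-\varepsilon)|x|^2|y|^2\le|\mu(x,y)|^2\le(1+\varepsilon)|x|^2|y|^2\qquad\text{for all }x,y\in\mathbb R^n .$$

We want to know the least dimension $N=N(n,\varepsilon)$ for which such a map exists. Equivalently, $N(n,\varepsilon)$ is the least number of linear measurements with the restricted isometry property on real matrices of rank one.

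The case $\varepsilon=0$ is Hurwitz's problem on composition of sums of squares (see [9]). Put $\sigma(n):=N(n,0)$. Hurwitz proved that $\sigma(n)=n$ only for $n=1,2,4,8$, and the Hurwitz–Radon identities give $\sigma(n)\le Cn^2/\log n$. As far as we know, all published lower bounds for $\sigma(n)$ are linear in $n$.

More is known for other coefficients. Over $\mathbb Z$, Hrubeš, Wigderson and Yehudayoff [6] proved the lower bound $cn^{6/5}$. Over $\mathbb C$, Hrubeš [5] constructed identities with $Cn^{1.62}$ squares, and this was recently lowered to $n^{\sqrt2+o(1)}$ in [12]. Zhang and Zhu [11] showed that a product of two sums of twelve squares needs fewer squares over $\mathbb C$ than over $\mathbb R$.

For $\varepsilon>0$, a Gaussian map gives (cf. [2])

$$(2)\qquad N(n,\varepsilon)\le Cn\varepsilon^{-2}.$$

If (1) is required for complex vectors and Hermitian norms, polarization shows that the Gram operator of $\mu$ is close to the identity. A comparison of rank and trace, as in [1], then shows that (2) is optimal. For real vectors this argument fails, because $|\mu(x,y)|^2$ determines only a symmetrization of the Gram operator. The Hurwitz–Radon identities exploit exactly this freedom. In particular, the results above leave open whether $N(n,\varepsilon)\le Cn$ with a constant independent of $\varepsilon$.

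We prove that, for every $\varepsilon$ and all large $n$, estimate (2) can be reversed up to a universal constant. The method also gives a superlinear lower bound for $\sigma(n)$, but it does not determine the order of $\sigma(n)$. For exact identities in which one of the forms is $\langle x,y\rangle$, we obtain the exponent $3/2$. This is large enough to separate the real and the complex growth rates.

Section 2 contains the statements. In Section 3 we bound the odd moments of the partial transpose of a Gram operator, which is the main step toward reversing (2). The remaining proofs are in Section 4.

**2. Notation and main results.** The letters $c$ and $C$ stand for positive absolute constants, not necessarily the same in different formulas, and $c(k),C(k)$ for constants that depend on $k$. All spaces are finite-dimensional. Matrices and tensors carry the usual inner product, with norm $\|\cdot\|_{\mathrm{HS}}$. For a linear or multilinear map $T$, we let $\|T\|$ be the supremum of $|T|$ over real unit vectors.

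The principal result is the following.

THEOREM 1. *For $n\ge2$ and $0<\varepsilon\le1/2$,*

$$(3)\qquad cn\min\{\varepsilon^{-2},\log n\}\le N(n,\varepsilon)\le Cn\varepsilon^{-2}.$$

*Thus $N(n,\varepsilon)$ is of order $n\varepsilon^{-2}$ when $n\ge\exp(\varepsilon^{-2})$. Moreover, for $0\le\varepsilon\le1/2$,*

$$(4)\qquad N(n,\varepsilon)\ge cn\min\{\varepsilon^{-3/2},n^{1/8}\}.$$

The same answer holds for any fixed number of factors. Let $N_k(n,\varepsilon)$ be the least $N$ for which some linear map $(\mathbb R^n)^{\otimes k}\to\mathbb R^N$ preserves the squared norms of all tensors $x_1\otimes\cdots\otimes x_k$ with relative error at most $\varepsilon$.

COROLLARY 1. *For $k\ge2$, $0<\varepsilon\le1/2$ and $n\ge\exp(\varepsilon^{-2})$,*

$$cn\varepsilon^{-2}\le N_k(n,\varepsilon)\le C(k)n\varepsilon^{-2}.$$

Write the coordinates of a bilinear map $\mu:\mathbb R^n\times\mathbb R^n\to\mathbb R^N$ as $x^TM_ky$, $1\le k\le N$. Its Gram operator $G$ and the partial transpose $H$ of $G$ act on $n\times n$ matrices by

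$$G(X):=\sum_k\langle M_k,X\rangle M_k,\qquad H(X):=\sum_kM_kX^TM_k .$$

Both are self-adjoint, and $G$ is positive semidefinite of rank at most $N$.

If (1) holds with $N$ much smaller than $n\varepsilon^{-2}$, then $H$ is close to $-G$. The large eigenvalues of $H$ are then mostly negative. We exclude this with the next estimate, which holds for every bilinear map and improves the trivial bound by a factor of order $n^{1/4}$.

THEOREM 2. *For every bilinear map $\mu:\mathbb R^n\times\mathbb R^n\to\mathbb R^N$ and every odd $j\ge3$,*

$$(5)\qquad |\operatorname{tr}H^j|\le4n^{j+3/4}\|\mu\|^{2j}.$$

The proof of Theorem 2 uses one recent external result, the weak multiplicativity theorem of [13], which is stated in Section 3.

Our last theorem concerns Lagrange's identity. For $\mathbb F=\mathbb R$ or $\mathbb C$, let $L_{\mathbb F}(n)$ be the least number of bilinear forms $f_k$ over $\mathbb F$ such that

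$$(6)\qquad \Big(\sum_{i=1}^nx_i^2\Big)\Big(\sum_{i=1}^ny_i^2\Big)-\Big(\sum_{i=1}^nx_iy_i\Big)^2=\sum_kf_k(x,y)^2 .$$

The classical identity has $n(n-1)/2$ terms.

THEOREM 3. *For $n\ge2$,*

$$(7)\qquad L_{\mathbb R}(n)\ge\frac{2n(n-1)}{9+\sqrt{4n+17}}=(1-o(1))n^{3/2}.$$

For $n=8$, equality in (7) is attained by the seven imaginary coordinates of the octonion product $x\bar y$. Integer identities of the form (6) correspond to the full intercalate matrices of [6], where the exponent $3/2$ arises from a counting argument. That argument depends on the coefficients being $0$ and $\pm1$. Our proof of Theorem 3 is elementary and does not use [13].

COROLLARY 2. *As $n\to\infty$, we have $L_{\mathbb R}(n)/L_{\mathbb C}(n)\ge n^{3/2-\sqrt2-o(1)}$.*

REMARK. Since $N(n,\varepsilon)\le n^2$, some restriction on $\varepsilon$ is needed for (2) to be sharp. It is natural to expect sharpness for $\varepsilon\ge n^{-c}$. Below the range $\varepsilon\ge(\log n)^{-1/2}$, however, our lower bounds do not match (2).

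**3. Tensor products and odd moments.** A quantum channel is a completely positive, trace-preserving linear map $\Phi$ between complex matrix algebras. Let $\nu(\Phi)$ be the maximum of the largest eigenvalue of $\Phi(\rho)$ over all positive semidefinite $\rho$ of trace one. Weak multiplicativity of $\nu$ was established for random channels by Montanaro [7]. We need the general statement from [13], Section 3.3, in the case $p=\infty$: *for every quantum channel $\Phi$ and every $m\ge1$,*

$$(8)\qquad \nu(\Phi^{\otimes m})\le\nu(\Phi)^{m/2}.$$

Only $m=3$ will be used. We first turn (8) into a statement about real trilinear forms.

LEMMA 1. *For $i=1,2,3$, let $T_i$ be a trilinear form on a product $U_i\times V_i\times W_i$ of Euclidean spaces. Suppose that $\|T_i\|\le1$ and*

$$\|T_i(\cdot,v,\cdot)\|_{\mathrm{HS}}\le\sqrt n\,|v|\qquad\text{for }v\in V_i .$$

*Then $T_1\otimes T_2\otimes T_3$, as a trilinear form on $\bigotimes_iU_i\times\bigotimes_iV_i\times\bigotimes_iW_i$, has norm at most $4n^{3/4}$.*

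PROOF. Let $U,V,W$ be the orthogonal sums of the spaces $U_i,V_i,W_i$, and put $T(u,v,w):=\sum_iT_i(u_i,v_i,w_i)$. The form $T$ satisfies both assumptions, and $T_1\otimes T_2\otimes T_3$ is a restriction of $T^{\otimes3}$. By adding to $U$ a subspace on which $T$ vanishes, we may assume that $D:=\dim U\ge n$.

Fix an orthonormal basis $(e_k)$ of $W$ and define $A_k:V\to U$ by

$$\langle u,A_kv\rangle=n^{-1/2}T(u,v,e_k).$$

By the second assumption, $Q:=I-\sum_kA_k^TA_k$ is positive semidefinite. Hence, on the complexified spaces,

$$\Phi(\rho):=\Phi_0(\rho)+\operatorname{tr}(Q\rho)\frac ID,\qquad \Phi_0(\rho):=\sum_kA_k\rho A_k^T,$$

defines a quantum channel.

For complex unit vectors $u=u'+iu''$ and $v=v'+iv''$, the triangle inequality gives

$$\Big(\sum_k|\langle u,A_kv\rangle|^2\Big)^{1/2}\le n^{-1/2}(|u'|+|u''|)(|v'|+|v''|)\le2n^{-1/2}.$$

Therefore $\nu(\Phi)\le4/n+1/D\le5/n$.

The difference $\Phi^{\otimes3}-\Phi_0^{\otimes3}$ is completely positive. So, by (8), all real unit vectors $u\in U^{\otimes3}$ and $v\in V^{\otimes3}$ satisfy

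$$n^{-3}|T^{\otimes3}(u,v,\cdot)|^2=\langle u,\Phi_0^{\otimes3}(vv^T)u\rangle\le\nu(\Phi^{\otimes3})\le(5/n)^{3/2}.$$

It remains to note that $5^{3/4}<4$. □

For a sequence $A=(A_k)_{k\le N}$ of $n\times n$ matrices, write $\|A\|_{\mathrm{HS}}^2:=\sum_k\|A_k\|_{\mathrm{HS}}^2$.

LEMMA 2. *Suppose that $\|\mu\|\le1$. Then, for any three such sequences $A,B,F$,*

$$(9)\qquad \Big|\sum_{p,q,r}\operatorname{tr}(A_pM_q^TB_rM_p^TF_qM_r^T)\Big|\le4n^{3/4}\|A\|_{\mathrm{HS}}\|B\|_{\mathrm{HS}}\|F\|_{\mathrm{HS}} .$$

PROOF. Consider the form $\langle\mu(x,y),z\rangle$ with three different orders of its arguments:

$$T_1(x,z,y)=T_2(y,x,z)=T_3(z,y,x):=\langle\mu(x,y),z\rangle .$$

Each $T_i$ has norm at most $1$. Fixing its middle argument $v$ leaves a bilinear form of norm at most $|v|$ and rank at most $n$. Thus Lemma 1 applies.

In coordinates, the sum in (9) equals

$$\sum A_p(a,b)\,B_r(a',b')\,F_q(a'',b'')\;M_r(a,b'')\,M_q(a',b)\,M_p(a'',b').$$

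The last three factors are the coefficients of $T_1$ at $(a,r,b'')$, of $T_2$ at $(b,a',q)$ and of $T_3$ at $(p,b',a'')$. Regard $A$, $B$ and $F$ as tensors indexed by $(a,b,p)$, $(r,a',b')$ and $(b'',q,a'')$, respectively. The sum is then $(T_1\otimes T_2\otimes T_3)(A,B,F)$, and (9) follows. □

PROOF OF THEOREM 2. By homogeneity, we may assume that $\|\mu\|\le1$. Then $\sum_k|M_k^Tx|^2=\sum_b|\mu(x,e_b)|^2\le n|x|^2$, and likewise in the other variable. Hence

$$(10)\qquad \sum_kM_kM_k^T\le nI,\qquad\sum_kM_k^TM_k\le nI,\qquad\|M\|_{\mathrm{HS}}\le n .$$

Let $j=2m+3$. Since $H^2(X)=\sum_{k,l}M_kM_l^TXM_l^TM_k$, we have $H^{2m}(X)=\sum_wU_wXV_w^T$, where $w=(k_1,l_1,\ldots,k_m,l_m)$ and

$$U_w:=M_{k_1}M_{l_1}^T\cdots M_{k_m}M_{l_m}^T,\qquad V_w:=M_{k_1}^TM_{l_1}\cdots M_{k_m}^TM_{l_m}.$$

For $m=0$ there is a single term, with $U_w=V_w=I$. Summing over one index at a time and using (10), we get

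$$(11)\qquad \sum_wU_w^TU_w\le n^{2m}I,\qquad\sum_wV_wV_w^T\le n^{2m}I .$$

Next, $H^3(X)=\sum_{p,q,r}M_pM_q^TM_rX^TM_rM_q^TM_p$, and the operator $X\mapsto PX^TQ$ has trace $\operatorname{tr}(PQ^T)$. Consequently,

$$\operatorname{tr}H^j=\sum_w\sum_{p,q,r}\operatorname{tr}\big(U_wM_p\,M_q^T\,M_rV_w\,M_p^T\,M_q\,M_r^T\big).$$

Apply Lemma 2 for each $w$, with $A_p=U_wM_p$, $B_r=M_rV_w$ and $F_q=M_q$. By the Cauchy–Schwarz inequality, (10) and (11),

$$\begin{aligned}|\operatorname{tr}H^j|&\le4n^{3/4}\|M\|_{\mathrm{HS}}\Big(\sum_{w,p}\|U_wM_p\|_{\mathrm{HS}}^2\Big)^{1/2}\Big(\sum_{w,r}\|M_rV_w\|_{\mathrm{HS}}^2\Big)^{1/2}\\&\le4n^{3/4}n^{2m}\|M\|_{\mathrm{HS}}^3\le4n^{j+3/4}.\qquad\square\end{aligned}$$

A single odd moment can be dominated by a few very large eigenvalues. To compare the positive and negative parts of the spectrum in the Hilbert–Schmidt norm, we use all the odd moments at once.

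LEMMA 3. *Let $(\lambda_i)$ be a finite sequence of real numbers such that $|\sum_i\lambda_i^j|\le ab^j$ for all odd $j\ge3$, where $a,b>0$. Then, for every $T>0$,*

$$(12)\qquad \frac19\sum_{\lambda_i\le-1/T}\lambda_i^2\le\sum_{\lambda_i>0}\lambda_i^2+aT^{-2}e^{bT}.$$

PROOF. Define

$$g(\lambda):=\int_0^T\frac{s\lambda-\sin(s\lambda)}{s^3}\,ds=\sum_{j\ge3,\ j\text{ odd}}(-1)^{(j-3)/2}\frac{T^{j-2}\lambda^j}{(j-2)\,j!}.$$

The series shows that $|\sum_ig(\lambda_i)|\le aT^{-2}e^{bT}$. A change of variables in the integral gives

$$g(\lambda)=\lambda|\lambda|\varphi(T|\lambda|),\qquad\varphi(u):=\int_0^u\frac{v-\sin v}{v^3}\,dv .$$

The function $\varphi$ is nonnegative and increasing. Moreover,

$$\varphi(1)\ge\int_0^1\Big(\frac16-\frac{v^2}{120}\Big)dv>\frac19,\qquad\varphi(\infty)\le\int_0^3\frac{dv}6+\int_3^\infty\frac{v+1}{v^3}\,dv<1 .$$

Separating the positive and negative terms of $\sum_ig(\lambda_i)$ yields (12). □

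**4. Proofs.** We begin by recording what $|\mu(x,y)|^2$ says about $G$ and $H$. We have

$$(13)\qquad \langle(G+H)(x'y'^T),xy^T\rangle=\langle\mu(x,y),\mu(x',y')\rangle+\langle\mu(x,y'),\mu(x',y)\rangle .$$

The right-hand side is symmetric in $x,x'$ and symmetric in $y,y'$. By polarization, it is the only four-linear form with these symmetries that equals $2|\mu(x,y)|^2$ when $x'=x$ and $y'=y$.

LEMMA 4. *Suppose that $\mu$ satisfies (1), and put $\eta:=2\varepsilon+2n^{-1/2}$. Then*

$$\|G+H\|\le\eta n\qquad\text{and}\qquad\|G+H\|_{\mathrm{HS}}\le\eta n^{3/2}.$$

PROOF. Let $E:=G+H-2\,\mathrm{Id}$ and $e(x,y,x',y'):=\langle E(x'y'^T),xy^T\rangle$. The form $e$ has the symmetries of (13), and $|e(x,y,x,y)|\le2\varepsilon$ for unit vectors $x,y$.

A symmetric bilinear form has the same norm as its quadratic form. Using this fact in $x,x'$ and then in $y,y'$, we get $\|e\|\le2\varepsilon$. So $E$ is an $n\times n$ array of $n\times n$ blocks, each of operator norm at most $2\varepsilon$. It follows that $\|E\|\le2\varepsilon n$ and $\|E\|_{\mathrm{HS}}\le2\varepsilon n^{3/2}$. Since $\|\mathrm{Id}\|=1$ and $\|\mathrm{Id}\|_{\mathrm{HS}}=n$, the lemma follows. □

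The upper estimate is standard, and we include its short proof.

LEMMA 5. *For $k\ge2$ and $0<\varepsilon\le1/2$, we have $N_k(n,\varepsilon)\le C4^kkn\varepsilon^{-2}$.*

PROOF. Let $\Gamma$ be an $N\times n^k$ matrix with independent $\mathcal N(0,1/N)$ entries, and put

$$f(x_1,\ldots,x_k):=|\Gamma(x_1\otimes\cdots\otimes x_k)|^2-|x_1|^2\cdots|x_k|^2 .$$

For fixed unit vectors $x_i$, the usual bound for $\chi^2$ variables gives

$$\mathbf P(|f|>2^{-k}\varepsilon)\le2\exp(-4^{-k}\varepsilon^2N/8).$$

Let $\mathcal S$ be a $1/4$-net of the unit sphere with at most $9^n$ points. The norm of a quadratic form is at most twice its largest absolute value on $\mathcal S$ (cf. [10], Chapter 4). As $f$ is quadratic in each variable, its largest absolute value on the product of spheres is at most $2^k\max_{\mathcal S^k}|f|$. By the union bound, this is at most $\varepsilon$ with positive probability once $N\ge C4^kkn\varepsilon^{-2}$. □

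PROOF OF THEOREM 1. The upper bound in (3) is Lemma 5 with $k=2$.

For the lower bounds, let $\mu$ satisfy (1) with $0\le\varepsilon\le1/2$. Put $t:=N/n$ and let $\eta$ be as in Lemma 4. The map $\mu(x,\cdot)$ is injective for $x\neq0$, so $t\ge1$. If $\eta>1/(48\sqrt t)$, then $t\ge c\min\{\varepsilon^{-2},n\}$, and both lower bounds hold. We may therefore assume that

$$(14)\qquad \eta\le\frac1{48\sqrt t}.$$

Let $\alpha_1\ge\cdots\ge\alpha_{n^2}$ be the eigenvalues of $G/n$, and let $\lambda_1\le\cdots\le\lambda_{n^2}$ be those of $H/n$.

We first bound the positive part of the spectrum of $H/n$. Since $H\le G+H$, Weyl's monotonicity theorem and Lemma 4 give

$$(15)\qquad \max_i\lambda_i\le\eta,\qquad\sum_{\lambda_i>0}\lambda_i^2\le\eta^2n .$$

Next, we show that the negative part is large. By the Hoffman–Wielandt inequality (see [4]), applied to $G/n$ and $-H/n$,

$$(16)\qquad \sum_i(\alpha_i+\lambda_i)^2\le\eta^2n .$$

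At most $N$ of the $\alpha_i$ are nonzero, and

$$\sum_i\alpha_i=\frac1n\sum_{a,b}|\mu(e_a,e_b)|^2\ge\frac n2 .$$

Hence, with $T:=4t$,

$$\Big(\sum_i(\alpha_i-1/T)_+^2\Big)^{1/2}\ge\frac1{\sqrt N}\Big(\frac n2-\frac NT\Big)=\frac{\sqrt n}{4\sqrt t}.$$

The function $s\mapsto(s-1/T)_+$ is $1$-Lipschitz, so (14) and (16) imply

$$(17)\qquad \sum_{\lambda_i\le-1/T}\lambda_i^2\ge\sum_i(-\lambda_i-1/T)_+^2\ge n\Big(\frac1{4\sqrt t}-\eta\Big)^2\ge\frac n{64t}.$$

We now compare the two parts. Since $\|\mu\|^2\le3/2$, Theorem 2 shows that Lemma 3 applies with $a=4n^{3/4}$ and $b=3/2$. Substituting (14), (15) and (17) into (12), we obtain

$$\frac n{576t}\le\frac n{2304t}+\frac{n^{3/4}e^{6t}}{4t^2}.$$

As $t\ge1$, this gives $n^{1/4}\le192e^{6t}\le e^{12t}$. Thus $t\ge(\log n)/48$, which completes the proof of (3).

For (4), we use only the third moment. By (17),

$$\sum_{\lambda_i<0}|\lambda_i|^3\ge\frac1T\cdot\frac n{64t}=\frac n{256t^2}.$$

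On the other hand, $\sum_{\lambda_i>0}\lambda_i^3\le\eta^3n$ by (15), and $|\sum_i\lambda_i^3|\le14n^{3/4}$ by Theorem 2. Therefore

$$\frac1{256t^2}\le\eta^3+14n^{-1/4}\le C(\varepsilon^3+n^{-1/4}),$$

and (4) follows. □

PROOF OF COROLLARY 1. Fixing unit vectors in all factors but two shows that $N_k(n,\varepsilon)\ge N(n,\varepsilon)$. Now apply Theorem 1 and Lemma 5. □

The proof of Theorem 3 evaluates one tensor contraction in two ways. Rost [8] used computations of this kind to find the dimensions of vector product algebras. In our setting the target dimension is free and one term cannot be evaluated, but that term is a sum of squares.

PROOF OF THEOREM 3. Suppose that (6) holds with real forms $f_k(x,y)=x^TM_ky$, $1\le k\le N$. Taking $y=x$ shows that every $M_k$ is skew-symmetric. After an orthogonal transformation of $\mathbb R^N$, we may assume that the $M_k$ are pairwise orthogonal. Put

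$$\beta_k:=\|M_k\|_{\mathrm{HS}}^2=-\operatorname{tr}M_k^2,\qquad s_p:=\sum_k\beta_k^p .$$

Then $G(M_k)=\beta_kM_k$ and $G(X^T)=-G(X)$.

By (6) and polarization, the form (13) equals

$$2\langle x,x'\rangle\langle y,y'\rangle-\langle x,y\rangle\langle x',y'\rangle-\langle x,y'\rangle\langle x',y\rangle .$$

That is, $G(X)+H(X)=2X-(\operatorname{tr}X)I-X^T$. Replacing $X$ by $X^T$, we get

$$(18)\qquad \Psi(X):=\sum_kM_kXM_k=2X^T-X-(\operatorname{tr}X)I+G(X).$$

In particular,

$$(19)\qquad \sum_kM_k^2=-(n-1)I,\qquad s_1=n(n-1),\qquad\Psi(M_k)=(\beta_k-3)M_k .$$

Consider

$$P:=\sum_{i,j,k}\operatorname{tr}(M_iM_kM_iM_jM_kM_j).$$

Summing over $i$ and $j$ first and using (19), we find

$$(20)\qquad P=\sum_k\operatorname{tr}\big(\Psi(M_k)^2\big)=-\sum_k\beta_k(\beta_k-3)^2=-s_3+6s_2-9s_1 .$$

Now sum over $k$ first. Let $Y_{ij}:=M_iM_j$, so that $Y_{ij}^T=M_jM_i$. By (18),

$$P=\sum_{i,j}\langle\Psi(Y_{ij}),Y_{ij}\rangle=\sum_{i,j}\Big(2\operatorname{tr}(Y_{ij}^2)-\|Y_{ij}\|_{\mathrm{HS}}^2-(\operatorname{tr}Y_{ij})^2+\langle G(Y_{ij}),Y_{ij}\rangle\Big).$$

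The last term is nonnegative. The other three are computed from (19) and the orthogonality of the $M_k$:

$$\sum_{i,j}\operatorname{tr}(Y_{ij}^2)=\sum_j\operatorname{tr}\big(\Psi(M_j)M_j\big)=3s_1-s_2,$$

$$\sum_{i,j}\|Y_{ij}\|_{\mathrm{HS}}^2=(n-1)s_1,\qquad\sum_{i,j}(\operatorname{tr}Y_{ij})^2=s_2 .$$

Hence $P\ge(7-n)s_1-3s_2$. Together with (20), this gives

$$s_3-9s_2-(n-16)s_1\le0 .$$

Let $m:=s_2/s_1$. Since $s_2^2\le s_1s_3$, we get $m^2-9m-(n-16)\le0$, and so

$$m\le\tfrac12\big(9+\sqrt{4n+17}\big).$$

Finally, $s_1^2\le Ns_2$ gives $N\ge s_1/m$, which is (7). □

PROOF OF COROLLARY 2. By [12], Theorem 35, the product of two sums of $n$ squares is a sum of $n^{\sqrt2+o(1)}$ squares of complex bilinear forms. Adding the form $\sqrt{-1}\sum_ix_iy_i$ produces an identity (6). Thus $L_{\mathbb C}(n)\le n^{\sqrt2+o(1)}$, and the claim follows from Theorem 3. □

In the language of [3], Theorem 3 bounds from below the rank of every point in the Gram spectrahedron of the left-hand side of (6). Corollary 2 shows that positivity is essential for this bound.
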